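\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{{\mathbf R}}
\newcommand{\Len}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}
\newcommand{\Bu}{{\rm b}}
\newcommand{\p}{\partial}
\newcommand{\Rc}{{\rm Ric}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Fl}{{\sf Fl}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Lorentzian splitting for Lipschitz and Sobolev metrics]{A Lorentzian splitting theorem for Lipschitz and Sobolev metrics and weights}
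\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a globally hyperbolic spacetime with locally Lipschitz metric and weight splits isometrically if it contains a complete timelike line and its Bakry--\'Emery Ricci tensor is distributionally nonnegative in timelike directions. The result persists below Lipschitz regularity. For metrics and weights in $W^{1,q}_{loc}$, with $q$ larger than the dimension, it suffices that the metric be log-Lipschitz in one timelike direction; in general, the splitting holds if and only if no maximizer changes its causal character. This extends the $C^1$ theorem of Braun, Gigli, McCann, Ohanyan and S\"amann.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Lorentzian splitting theorems describe the borderline case of the singularity theorems of general relativity. If gravity is attractive, yet some observer maximizes proper time from the infinite past to the infinite future, then spacetime must be a static product. For smooth metrics this was proved by Eschenburg \cite{Esch}, by Galloway \cite{Gal} assuming only global hyperbolicity, and by Newman \cite{New} assuming only timelike geodesic completeness. However, many solutions of the Einstein equation are not smooth. Thin shells of matter and impulsive gravitational waves, for instance, are described by metrics which are Lipschitz but not $C^1$.

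Braun, Gigli, McCann, Ohanyan and S\"amann \cite{BGMOS1} found an elliptic proof of the smooth theorems, based on the $p$-d'Alembert operator studied in \cite{Octet}. In \cite{BGMOS2} they extended Galloway's theorem to metrics and weights of class $C^1$, and proposed the Lipschitz case as an open problem. For Lipschitz metrics, Calisti, Graf, Hafemann, Kunzinger and Steinbauer \cite{CGHKS} have proved Hawking's singularity theorem, and Braun and S\'alamo Candal \cite{BS} have proved the d'Alembert comparison theorem, leaving the splitting theorem for future work. Below Lipschitz regularity, Kunzinger, Reintjes, Steinbauer and Vega-Gonz\'alez \cite{KRSV} have obtained Hawking's theorem for H\"older metrics whose curvature lies in $L^p$. Here we prove the Lipschitz splitting theorem as a special case of a theorem for Sobolev metrics, whose curvature need not be a function.

Throughout, $M$ is a smooth, connected, second countable manifold of dimension $n\ge2$, and $n<q<\infty$. It carries a time-oriented metric $g\in W^{1,q}_{loc}$ of signature $(+,-,\dots,-)$ and a weight $V\in W^{1,q}_{loc}$. By Morrey's embedding, both are locally H\"older continuous with exponent $\alpha:=1-n/q$. We set $\mm:=e^{-V}\vol_g$.

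Causal curves are locally Lipschitz, and future-directed unless stated otherwise. Their length is $\Len(\sigma)=\int|\sigma'|$, where $|v|:=g(v,v)^{1/2}$. The {\bf time separation} $\ell(x,y)$ is the supremum of the lengths of causal curves from $x$ to $y$, with $\sup\emptyset=-\infty$. We write $x\le y$ if $\ell(x,y)\ge0$ and $x\ll y$ if $\ell(x,y)>0$, and define $J^\pm$ and $I^\pm$ accordingly. A {\bf maximizer} is a causal curve whose compact subarcs attain the supremum. A {\bf complete timelike line} is a maximizer $\gamma:\R\to M$ parametrized by proper time, so that $\ell(\gamma_s,\gamma_t)=t-s$ for $s<t$. As in \cite{Sae}, $(M,g)$ is {\bf globally hyperbolic} if no inextendible causal curve is contained in a compact set and all diamonds $J^+(x)\cap J^-(y)$ are compact.

For $N\in(-\infty,1)\cup[n,\infty]$ put $\kappa:=1/(N-n)$, with the conventions that $\kappa=0$ if $N\in\{n,\infty\}$ and $V=0$ if $N=n$. In all cases
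\begin{equation}\label{kappa}
\kappa>-\frac1{n-1}.
\end{equation}
The Bakry--\'Emery Ricci tensor
\[
\Rc^{(g,N,V)}:=\Rc+\Hess V-\kappa\,dV\otimes dV
\]
is defined as a distribution in the sense of Geroch and Traschen \cite{GT87}.

\begin{definition}[Energy condition]
The {\bf Bakry--\'Emery energy condition} holds if the distribution $\Rc^{(g,N,V)}(X,X)$ is nonnegative for every smooth timelike vector field $X$.
\end{definition}

For H\"older metrics, a maximizer can be partly null and partly timelike \cite{CG,KS}. We use two conditions which exclude this.

\begin{definition}[Log-Lipschitz in time; timelike regular]\label{D:reg}
The metric $g$ is {\bf log-Lipschitz in time} if every point lies in a smooth chart $(x^0,\dots,x^{n-1})$ in which $e_0=\p/\p x^0$ is timelike and
\[
|g_{ij}(x+se_0)-g_{ij}(x)|\le C|s|\log(1/|s|)\qquad\text{for }0<|s|\le\tfrac12 .
\]
It is {\bf timelike regular} if every maximizer of positive length has a $C^1$ parametrization whose velocity is everywhere timelike.
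\end{definition}

Locally Lipschitz metrics are log-Lipschitz in time. Proposition \ref{P:loglip} shows that metrics which are log-Lipschitz in time are timelike regular.

\begin{theorem}[Splitting for Lipschitz and Sobolev metrics]\label{T:main}
Let $(M,g)$ be globally hyperbolic, with $g,V\in W^{1,q}_{loc}$ for some $q>n$. Suppose $g$ is locally Lipschitz, or log-Lipschitz in time, or merely timelike regular. Let $N\in[n,\infty)$; if $V$ is bounded above, $N\in(-\infty,1)\cup\{\infty\}$ is also allowed. Assume the Bakry--\'Emery energy condition, and that $M$ contains a complete timelike line $\gamma$.

Then there are a smooth manifold $S$, a complete Riemannian metric $h$ and a weight $V_S$ on $S$, both of class $W^{1,q}_{loc}$, and a $C^1$ diffeomorphism $\Phi:\R\times S\to M$ of class $W^{2,q}_{loc}$, such that:
\begin{itemize}
\item[-] $\Phi^*g=dt^2-h$;
\item[-] there is $z_0\in S$ with $\Phi(t,z_0)=\gamma_t$ for all $t$;
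\item[-] $V(\Phi(t,z))=V_S(z)$, so that $\mm$ corresponds to $dt\otimes e^{-V_S}\vol_h$;
\item[-] $\Rc^{(h,N-1,V_S)}\ge0$ distributionally.
\end{itemize}
If $g$ is locally Lipschitz, so is $h$, and $\Phi\in C^{1,1}_{loc}$. If $g$ is $C^1$, so is $h$, and $\Phi\in C^2$.
\end{theorem}

The case $g,V\in C^1$ and $N\in[n,\infty)$ is the main theorem of \cite{BGMOS2}. The remaining values of $N$ are not treated there. For smooth data they go back to Case \cite{Case} and Woolgar--Wylie \cite{WW}.

\begin{remark}[Timelike regularity is necessary]
In a product $dt^2-h$, a causal curve $(t,\zeta_t)$ has length $\int(1-|\zeta'|_h^2)^{1/2}dt$. By Jensen's inequality, reparametrizing $\zeta$ increases this length unless $|\zeta'|_h$ is constant. Since maximizers are $C^1$ (Lemma \ref{L:C1}), the conclusion of Theorem \ref{T:main} therefore implies timelike regularity. Under the other hypotheses, $M$ splits if and only if $g$ is timelike regular.
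\end{remark}

\begin{remark}[Metrics which are not Lipschitz]
Metrics whose first derivatives are locally in BMO, such as those in $W^{2,n}_{loc}$, are log-Lipschitz and lie in every $W^{1,q}_{loc}$. Definition \ref{D:reg} also permits much rougher behaviour in space. For example, let $\frac13<\beta<1$ and consider $dt^2-(1+|x|^\beta)^{-2}|dx|^2$ on $\R\times\R^2$. The spatial metric is complete, and has nonnegative curvature because $\log(1+|x|^\beta)$ is subharmonic. This spacetime satisfies our hypotheses for $3<q<2/(1-\beta)$, although its metric is only $\beta$-H\"older.
\end{remark}

We follow the overall plan of \cite{BGMOS2}, and take from it the notion of curves adapted to the line. Several of its steps rely on the geodesic equation, on pointwise curvature bounds for smooth approximations, or on the flow of a $C^1$ vector field. None of these is available here, and we replace them as follows.

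Compactness of maximizers comes from a Campanato estimate (Lemma \ref{L:C1}). The smooth approximations satisfy the energy condition only up to an error which is small in $L^{q/2}$. Since $q/2>n/2$, the integral estimate of Petersen and Wei \cite{PW} can absorb this error; integral curvature bounds were brought to Lipschitz spacetimes in \cite{CGHKS,BS}. By applying the estimate twice, we obtain d'Alembert comparison even when $q\le N$ (Proposition \ref{P:comparison}). The weak Harnack inequality, applied before passing to the Busemann limit, then shows that the forward and backward Busemann functions coincide near each adapted curve (Proposition \ref{P:agree}).

The Bochner identity makes their common gradient parallel (Proposition \ref{P:parallel}). A priori this vector field is only H\"older continuous. We construct its flow from first integrals, obtained by expanding harmonic functions in power series along the field (Proposition \ref{P:box}). Section \ref{S:global} globalizes the resulting local product, and an appendix collects the linear elliptic theory used.

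\section{Distributional curvature and mollified metrics}

Fix a smooth complete Riemannian metric $\tilde g$ on $M$. We write $g_1\prec g_2$ if every $g_1$-causal vector is $g_2$-timelike. From now on $g$ is globally hyperbolic. We use the following results of S\"amann \cite{Sae}, valid for all continuous globally hyperbolic metrics.
\begin{itemize}
\item[(G1)] If $K,K'$ are compact, so is $J^+(K)\cap J^-(K')$. The causal curves in a compact set have uniformly bounded $\tilde g$-length.
\item[(G2)] Any two points $x\le y$ are joined by a maximizer. In particular $\ell<\infty$.
\item[(G3)] There is a smooth globally hyperbolic metric $g'\succ g$.
\end{itemize}
We fix such a $g'$. Every smooth Lorentzian metric $\prec g'$ is again globally hyperbolic.

Write $u=(g,V)$ and $R[u]=\Rc^{(g,N,V)}$. In any chart,
\begin{equation}\label{structure}
R[u]=A(g)\,\p^2u+B(g)(\p u,\p u),
\end{equation}
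where the coefficients $A$ and $B$ depend smoothly on the matrix $g$. The first term means $\p(A(g)\p u)-\p(A(g))\p u$. Thus $R[u]$ acts on compactly supported test tensors in $C^0\cap W^{1,2}$. The result depends continuously on both $u$ and the test tensor in the local $C^0\cap W^{1,2}$ topology. Put $\dv_VX:=\dv X-dV(X)$.

\begin{lemma}[Bochner form of the energy condition]\label{L:bochner}
For a vector field $X$ and a compactly supported function $\phi$, both in $C^0\cap W^{1,2}_{loc}$, set
\begin{align*}
\BB(X,\phi):=\int\Big[&\dv_V(\phi X)\dv_VX-d\phi(\nabla_XX)\\
&-\phi\tr(\nabla X\circ\nabla X)-\kappa\,\phi\,dV(X)^2\Big]d\mm .
\end{align*}
The energy condition holds if and only if $\BB(X,\phi)\ge0$ whenever $\phi\ge0$ and $X$ is timelike near $\spt\phi$. The same equivalence holds for Riemannian metrics, with no restriction on the direction of $X$.
\end{lemma}

\begin{proof}
For smooth data, the Ricci identity gives
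\[
\dv_V(\nabla_XX)-X(\dv_VX)=\tr(\nabla X\circ\nabla X)+(\Rc+\Hess V)(X,X).
\]
Integrating by parts yields $\BB(X,\phi)=\langle R[u](X,X),\phi\,\mm\rangle$. Both sides are continuous in $(g,V,X,\phi)$ for the local $C^0\cap W^{1,2}$ topology, so this identity holds in general. Finally, in the same topology, timelike fields and nonnegative densities are limits of smooth ones.
\end{proof}

Since $\BB$ involves only first derivatives, it is invariant under $C^1$ diffeomorphisms of class $W^{2,q}_{loc}$.

The next lemma is the Sobolev counterpart of approximation results of Graf \cite{Graf} and Calisti et al.\ \cite{CGHKS}.

\begin{lemma}[Approximation with small integral error]\label{L:approx}
Assume the energy condition. There are smooth Lorentzian metrics $g_j\prec g'$ and smooth weights $V_j\le\sup V$, with $V_j=0$ if $V=0$, which converge to $g$ and $V$ in $W^{1,q}_{loc}$ and have the following property. For each compact set $\KK\subset TM$ of $g$-timelike vectors, there are continuous functions $k_j\ge0$ tending to zero in $L^{q/2}_{loc}(M)$ such that, for large $j$,
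\[
\Rc^{(g_j,N,V_j)}(v,v)\ge-k_j(x)\qquad\text{for all }x\in M,\ v\in\KK\cap T_xM .
\]
\end{lemma}

\begin{proof}
Take a locally finite partition of unity $(\chi_i)$ with compact supports in charts. Let $u_{i,\eps}$ be the convolution of $u$, in the $i$-th chart, with a nonnegative mollifier $\rho_\eps$. Set
\[
u_\eps=(g_\eps,V_\eps):=\sum_i\chi_i\,u_{i,\min\{\eps,\eps_i\}},
\]
where the $\eps_i>0$ are so small that every $g_\eps$ is Lorentzian and $g_\eps\prec g'$. On a given compact set, all the minima equal $\eps$ once $\eps$ is small. Near $\spt\chi_i$ we have the standard estimates
\[
u_{i,\eps}\to u\text{ in }W^{1,q},\qquad\|u_{i,\eps}-u\|_{L^q}=O(\eps),\qquad\|\p^2u_{i,\eps}\|_{L^q}=o(1/\eps).
\]
By H\"older's inequality, the three expressions $A(g_\eps)\p^2u_{i,\eps}$, $A(g_{i,\eps})\p^2u_{i,\eps}$ and $A(g)\p^2u_{i,\eps}$ therefore differ by terms tending to zero in $L^{q/2}$. The quadratic terms in \eqref{structure} converge in $L^{q/2}$. Also $\p^2u_\eps-\sum\chi_i\p^2u_{i,\eps}\to0$ in $L^q_{loc}$, because $\sum\chi_i=1$. It follows that
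\[
R[u_\eps]-\sum_i\chi_iR[u_{i,\eps}]\to0\quad\text{in }L^{q/2}_{loc}.
\]
The commutator lemma \cite[Lem.~II.1]{DL} states that $a\,\p(f*\rho_\eps)-(a\,\p f)*\rho_\eps\to0$ in $L^{q/2}_{loc}$ for $a\in W^{1,q}$ and $f\in L^q$. With $a=A(g)$ and $f=\p u$, it gives $R[u_{i,\eps}]-R[u]*\rho_\eps\to0$ in $L^{q/2}$ near $\spt\chi_i$.

For small $\eps$, every $v\in\KK$ based in $\spt\chi_i$ remains timelike on the surrounding $\eps$-ball when extended with constant coefficients. Hence $(R[u]*\rho_\eps)(v,v)\ge0$. Take $\eps=1/j$, and let $k_j$ be a suitable constant times the $\tilde g$-norm of the sum of the errors above.
\end{proof}

\section{Compactness and causal character of maximizers}

In this section $(g_j)$ denotes either the constant sequence $g$ or the sequence of Lemma \ref{L:approx}. In both cases $g_j\to g$ locally uniformly, with uniform local $C^{0,\alpha}$ bounds. We write $\ell_j$ for the time separation of $g_j$.

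Lange, Lytchak and S\"amann \cite{LLS} proved that maximizers of $\alpha$-H\"older metrics are $C^{1,\alpha/4}$. We need a uniform version, and the following short argument also improves the exponent.

\begin{lemma}[Uniform regularity of maximizers]\label{L:C1}
Let $K\subset M$ be compact. For large $j$, the $g_j$-maximizers in $K$, parametrized by $\tilde g$-arclength, are $C^1$, and their velocities are uniformly $\alpha/2$-H\"older continuous.
\end{lemma}

\begin{proof}
Cover $K$ by finitely many coordinate balls on which the $g_j$ are close to the Minkowski metric. Let $\|\cdot\|$ be the Euclidean norm. We may assume that future causal vectors satisfy $\|v\|\le2v^0$, and that $g_j(w,w)\le-\frac12\|w\|^2$ when $w^0=0$. It suffices to treat a maximizer $\sigma$ which lies in one ball and is parametrized by $x^0$.

Let $I$ be a parameter interval. Let $v$ be the mean of $\sigma'$ over $I$, let $\lambda$ be the $g_j$-length of $\sigma|_I$ divided by $|I|$, and let $\bar g$ be the value of $g_j$ at some point of $\sigma(I)$. The vector $\sigma'-v$ has zero mean and zero time component. So the Cauchy--Schwarz inequality gives
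\[
\lambda^2\le\frac1{|I|}\int_I\bar g(\sigma',\sigma')+C|I|^\alpha
\le\bar g(v,v)-\frac1{2|I|}\int_I\|\sigma'-v\|^2+C|I|^\alpha .
\]
On the other hand, $\lambda^2\ge\bar g(v,v)-C|I|^\alpha$. Indeed, this is trivial unless the right side is positive, in which case the straight chord is a timelike competitor. Therefore
\[
\frac1{|I|}\int_I\|\sigma'-v\|^2\le C|I|^\alpha
\]
for every $I$. Campanato's characterization of H\"older continuity concludes the proof.
\end{proof}

For Lipschitz metrics, the causal character of maximizers was settled by Graf and Ling \cite{GL} and in \cite{LLS}. Like Graf and Ling, we displace the curve in a timelike direction.

\begin{proposition}[A criterion for timelike regularity]\label{P:loglip}
If $g$ is log-Lipschitz in time, then it is timelike regular.
\end{proposition}

\begin{proof}
Otherwise, by Lemma \ref{L:C1}, some $C^1$ maximizer $\sigma$ is timelike on an open interval and null at one of its endpoints. After reversing time if necessary, this is the left endpoint. Choose a chart there as in Definition \ref{D:reg}. After a linear change of coordinates preserving the direction of $e_0$, we may assume $g$ is close to the Minkowski metric.

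Parametrize $\sigma$ by $t=x^0$, so that $f:=|\sigma'|$ vanishes at $0$ and is positive on $(0,r]$ for all small $r$. Put $\beta:=\alpha/8$. By Lemma \ref{L:C1}, $f^2$ is $\alpha/2$-H\"older, so $f(t)=O(t^{2\beta})$.

Let $\varphi\ge0$ vanish at $0$ and $r$ and have small Lipschitz constant. Since $g(e_0,e_0)>0$, the curve $\hat\sigma:=\sigma+\varphi e_0$ satisfies
\[
Q:=g(\hat\sigma',\hat\sigma')\ge f^2+2E\varphi'-C_0\,\varphi\log(1/\varphi),\qquad E:=g(\sigma',e_0)\in[\tfrac12,2],
\]
where $C_0$ depends only on the chart. Fix $r$ so small that $(1+2\beta)(1-C_0r)>1+\beta$. For small $\rho>0$ put $\delta:=\rho^{1+2\beta}$, and define $\varphi$ in three pieces.
\begin{itemize}
\item[-] On $[0,\rho]$ let $\varphi=\rho^{2\beta}t$. Then $Q\ge\rho^{2\beta}/4$.
\item[-] On $[\rho,r/2]$ let $\varphi=\delta^{1-C_0(t-\rho)}$. Then $\varphi'=C_0\varphi\log(1/\delta)\ge C_0\varphi\log(1/\varphi)$, so $Q\ge f^2$.
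\item[-] On $[r/2,r]$ let $\varphi$ decrease affinely to zero. Since $\varphi\le\delta^{1-C_0r/2}$, we get $Q\ge f^2-O(\delta^{1-C_0r})$. Here $f$ is bounded below independently of $\rho$.
\end{itemize}
The Lipschitz constant of $\varphi$ tends to zero with $\rho$. Thus for small $\rho$ the curve $\hat\sigma$ is future causal, and
\[
\Len(\hat\sigma)-\Len(\sigma|_{[0,r]})\ge\tfrac12\rho^{1+\beta}-O(\rho^{1+2\beta})-O\big(\rho^{(1+2\beta)(1-C_0r)}\big)>0 .
\]
This contradicts maximality.
\end{proof}

From here on we adopt the hypotheses of Theorem \ref{T:main}. In particular, $g$ is timelike regular.

\begin{lemma}[Stability of maximizers]\label{L:stable}
Let $x_j\to x$ and $y_j\to y$.
\begin{itemize}
\item[(i)] Let $\sigma^j:[0,1]\to M$ be $g_j$-maximizers from $x_j$ to $y_j$ of constant $\tilde g$-speed. Then a subsequence converges in $C^1$, with convergent lengths, to a (possibly constant) $g$-maximizer from $x$ to $y$.
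\item[(ii)] If $x\ll y$, then $\ell_j(x_j,y_j)\to\ell(x,y)$.
\item[(iii)] Let $K\subset\{\ell>0\}$ be compact. There is a compact set of $g$-timelike vectors which, for large $j$, contains all $g_j$-unit velocities of all $g_j$-maximizers whose pair of endpoints lies in $K$.
\end{itemize}
In particular, $\ell$ is upper semicontinuous, the set $\{\ell>0\}$ is open, and $\ell$ is continuous on it.
\end{lemma}

\begin{proof}
Suppose $x\ll y$, and take a $C^1$ timelike maximizer from $x$ to $y$. Modifying it near its ends gives curves from $x_j$ to $y_j$ which converge to it in $C^1$. These are eventually $g_j$-timelike, so
\begin{equation}\label{lsc}
\liminf\ell_j(x_j,y_j)\ge\ell(x,y).
\end{equation}
The curves in (i) are $g'$-causal. By (G1) they lie in a compact set and have bounded $\tilde g$-length. By Lemma \ref{L:C1}, a subsequence converges in $C^1$ to a $g$-causal or constant curve $\sigma$, and the lengths converge to $\Len(\sigma)\le\ell(x,y)$. Equality is trivial if $\ell(x,y)=0$, and follows from \eqref{lsc} otherwise. This proves (i) and (ii).

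If (iii) failed, then (i) would produce a maximizer of positive length with a null velocity. This is excluded by timelike regularity. The last assertions follow by taking $g_j=g$.
\end{proof}

\section{Lorentz distances obey d'Alembert comparison}

Define the continuous function
\[
D:=\begin{cases}N-1&\text{if }N\in[n,\infty),\\[2pt]
(n-1)\,e^{2(\bar V-V)/(n-1)}&\text{otherwise, where }\bar V:=\sup_MV.\end{cases}
\]
We start with a one-dimensional estimate. Its first step is the argument of Petersen and Wei \cite{PW}, carried out in the weighted parameter used by Wylie--Yeroshkin \cite{WY} and Woolgar--Wylie \cite{WW}. Used directly in dimension $N$, that argument would require $q>N$. The second step avoids this restriction.

\begin{lemma}[Integral Riccati comparison]\label{L:riccati}
Let $V\in C^1([0,R])$ with $V\le\bar V$, and let $k\ge0$ be continuous on $[0,R]$. Let $J>0$ be smooth on $(0,R)$. Suppose $\theta:=J'/J$ satisfies $\theta=(n-1)/\tau+O(1)$ as $\tau\downarrow0$, and
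\begin{equation}\label{ray}
\theta'\le k-\frac{(\theta+V')^2}{n-1}-\kappa\,(V')^2 .
\end{equation}
Then
\[
\int_0^R(\theta-D/\tau)_+^q\,J\,d\tau\le C\int_0^Rk^{q/2}J\,d\tau .
\]
The constant $C$ depends only on $n,N,q$, upper bounds for $R$ and $|V|$, and a modulus of continuity of $V$.
\end{lemma}

\begin{proof}
{\sc Step 1.} Put $d:=n-1$, $a:=e^{2V/d}$, $s:=\int_0^\tau a^{-1}$ and $\Theta:=a\theta$. Then $dJ/ds=\Theta J$, and \eqref{ray} and \eqref{kappa} give $d\Theta/ds\le a^2k-\Theta^2/d$. The function $\psi:=(\Theta-d/s)_+$ is bounded near $0$. Where it is positive, $d\psi/ds\le a^2k-\psi^2/d-2\psi/s$. Hence
\[
\frac{d}{ds}(\psi^{q-1}J)\le\Big[(q-1)a^2k\psi^{q-2}-\frac{q-1-d}{d}\,\psi^q-\frac{2(q-1)-d}{s}\,\psi^{q-1}\Big]J .
\]
Since $q-1>d$, both subtracted terms have positive coefficients. Moreover $\psi^{q-1}J\to0$ as $s\downarrow0$. Integrating and using Young's inequality, we obtain
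\begin{equation}\label{step1}
\int_0^R\psi^qJ\,d\tau\le C\int_0^Rk^{q/2}J\,d\tau,\qquad\text{while}\quad\theta\le\frac d{as}+\frac\psi a .
\end{equation}
If $N\notin(n,\infty)$, then $d/(as)\le D/\tau$ and we are done.

{\sc Step 2.} Let $n<N<\infty$. The Cauchy--Schwarz inequality turns \eqref{ray} into $\theta'\le k-\theta^2/(N-1)$. The function $w:=(\theta-(N-1)/\tau)_+$ vanishes near $0$. Where it is positive, $w'\le k-w^2/(N-1)-2w/\tau$.

We have $as\ge\tau/2$ on an initial interval determined by the modulus of continuity of $V$. Thus $d/(as)\le2d/\tau+C$, and \eqref{step1} gives $\theta-2(q-1)/\tau\le C(1+\psi)$. Consequently, for some $c>0$,
\begin{align*}
(w^{q-1}J)'&\le\Big[(q-1)kw^{q-2}-\frac{q-1}{N-1}w^q+C(1+\psi)w^{q-1}\Big]J\\
&\le\big[C(k^{q/2}+\psi^q)-cw^q\big]J+Cw^{q-1}J .
\end{align*}
Multiply by $e^{-C\tau}$, integrate, and use \eqref{step1}.
\end{proof}

For Lipschitz metrics and $N\in[n,\infty)$, an inequality of the following form was obtained in \cite{BS} through optimal transport.

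\begin{proposition}[Weak d'Alembert comparison]\label{P:comparison}
Let $o\in M$. The function $r:=\ell(o,\cdot)$ is locally Lipschitz on $I^+(o)$. At each point $x$ where it is differentiable, $\nabla r(x)$ is the final unit velocity of any maximizer from $o$ to $x$. For all $0\le\phi\in C^1_c(I^+(o))$,
\begin{equation}\label{comparison}
-\int d\phi(\nabla r)\,d\mm\le\int\frac{D\phi}r\,d\mm .
\end{equation}
The time-reversed statements hold for $\ell(\cdot,o)$ on $I^-(o)$.
\end{proposition}

\begin{proof}
Let $(g_j,V_j)$ be given by Lemma \ref{L:approx}. Define $r_j,\mm_j,D_j$ from them, keeping the same constant $\bar V$. We recall some facts about smooth globally hyperbolic spacetimes; see \cite[Ch.~9]{BEE} and \cite{TG,McC}. The function $r_j$ is locally Lipschitz where it is positive. For a future unit vector $v$ at $o$, let $c(v)$ be the time up to which the geodesic $\exp_o(\tau v)$ exists and maximizes. Then $(\tau,v)\mapsto\exp_o(\tau v)$ maps $\{0<\tau<c(v)\}$ diffeomorphically onto an open set of full measure in $\{r_j>0\}$. In these coordinates $r_j=\tau$, its gradient is $\p_\tau$, and $\mm_j=J\,d\tau\,dv$. By the Raychaudhuri equation, $\theta_j:=\p_\tau\log J$ satisfies the hypotheses of Lemma \ref{L:riccati} with weight $V_j$, provided $\Rc^{(g_j,N,V_j)}(\p_\tau,\p_\tau)\ge-k$.

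Let $K\subset I^+(o)$ be a compact neighbourhood of $\spt\phi$. Let $\KK$ be the set given by Lemma \ref{L:stable}(iii) for $\{o\}\times K$, and let $K'$ be its projection to $M$. Then $r_j\to r$ uniformly on $K$, and the gradients of the $r_j$ lie in $\KK$ a.e.\ on $K$. So $r$ is locally Lipschitz in the interior of $K$, and there $dr_j\to dr$ weakly$^*$ in $L^\infty$.

Apply Lemma \ref{L:riccati}, with the functions $k_j$ of Lemma \ref{L:approx}, on each interval $[0,R]$ such that $R<c(v)$ and $\exp_o(Rv)\in K$. The velocities of these segments lie in $\KK$, so the constant is independent of $j$, $v$ and $R$. Taking the supremum over $R$ and integrating over $v$, we find that $\epsilon_j:=(\theta_j-D_j/r_j)_+$ satisfies
\[
\int_K\epsilon_j^q\,d\mm_j\le C\int_{K'}k_j^{q/2}\,d\mm_j\longrightarrow0 .
\]
For $R<c(v)$, integration by parts gives
\[
-\int_0^R(\p_\tau\phi)J\,d\tau=-(\phi J)(R)+\int_0^R\phi\,\theta_jJ\,d\tau\le\int_0^R\phi\Big(\frac{D_j}\tau+\epsilon_j\Big)J\,d\tau .
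\]
Let $R\uparrow c(v)$, integrate over $v$, and let $j\to\infty$. The left side is linear in $dr_j$, with uniformly convergent coefficients. This proves \eqref{comparison}.

Finally, suppose $r$ is differentiable at $x$. The reverse triangle inequality gives $dr(w)\ge|w|$ for all future timelike $w\in T_xM$. Equality holds at the final unit velocity $w_0$ of a maximizer from $o$. Differentiating at this minimum of $dr(w)-|w|$ yields $dr=g(w_0,\cdot)$.
\end{proof}

\section{The Busemann functions coincide near adapted curves}

On the open set $I(\gamma):=\bigcup_{t>0}I^+(\gamma_{-t})\cap I^-(\gamma_t)$, define
\[
\Bu_t^+:=t-\ell(\cdot,\gamma_t),\qquad\Bu_t^-:=\ell(\gamma_{-t},\cdot)-t,\qquad\Bu^\pm:=\lim_{t\to\infty}\Bu_t^\pm .
\]
By the reverse triangle inequality, $\Bu_t^+$ is nonincreasing in $t$, $\Bu_t^-$ is nondecreasing, and $\Bu_s^-\le\Bu_t^+$. So the limits are finite and $\Bu^-\le\Bu^+$. The same inequality shows that each of these functions $f$ is {\bf steep} where it is finite:
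\[
f(y)-f(x)\ge\ell(x,y)\qquad\text{for }x\le y .
\]

Following \cite{BGMOS2}, we call a $C^1$ timelike curve $\sigma$ in $I(\gamma)$ {\bf adapted} if it is parametrized by proper time on an open interval and
\[
\Bu^+(\sigma_s)=\Bu^-(\sigma_s)=s+{\rm const}.
\]
By steepness, adapted curves are maximizers. The line $\gamma$ is adapted. Let $U$ be the union of the images of all adapted curves.

The next statement is a version of the co-ray tangency property of \cite{BGMOS2}.

\begin{proposition}[Co-rays continue adapted curves]\label{P:coray}
Let $\sigma$ be adapted and $x=\sigma_0$. Let $x_j\to x$ and $t_j\to\infty$, and let $\eta^j$ be maximizers from $x_j$ to $\gamma_{t_j}$, parametrized by $\tilde g$-arclength. Then a subsequence converges in $C^1_{loc}([0,\infty))$ to a future inextendible timelike curve $\eta$. The curve $\sigma|_{\{s\le0\}}$ followed by $\eta$ is adapted, once it is parametrized by proper time. In particular, the initial unit velocities of the $\eta^j$ converge to $\sigma_0'$.
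\end{proposition}

\begin{proof}
Since $\ell(x_j,\gamma_{t_j})\to\infty$, the $\tilde g$-lengths of the $\eta^j$ diverge. Lemma \ref{L:stable} and a diagonal argument give a limit maximizer $\eta$ on $[0,\infty)$. It is inextendible by (G1). Put $L_\lambda:=\Len(\eta|_{[0,\lambda]})$ and $b_0:=\Bu^\pm(x)$.

For fixed large $T$ we have $\Bu^+_{t_j}(x_j)\le\Bu^+_T(x_j)\to\Bu^+_T(x)$. Hence $\limsup\Bu^+_{t_j}(x_j)\le b_0$. Along $\eta^j$, the increments of $\Bu^+_{t_j}$ equal those of proper time, so
\begin{equation}\label{calib}
\limsup_{j\to\infty}\Bu^+_{t_j}(\eta^j_\lambda)\le b_0+L_\lambda\qquad\text{for all }\lambda\ge0 .
\end{equation}
Let $z=\sigma_{-\delta}$ with $\delta>0$ small, and let $T$ be so large that $\gamma_{-T}\ll z$. The function $\Bu_T^-$ is continuous at $\eta_\lambda$ and bounded above by $\Bu^+_{t_j}$. Therefore
\[
\ell(z,\eta_\lambda)\le\Bu_T^-(\eta_\lambda)-\Bu_T^-(z)\le b_0+L_\lambda-\Bu_T^-(z).
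\]
As $T\to\infty$, the right side tends to $\delta+L_\lambda$. So the concatenated curve from $z$ to $\eta_\lambda$ is a maximizer of positive length. By timelike regularity, it is $C^1$ and timelike.

For $\mu>\lambda$ we now have $\eta_\lambda\ll\eta_\mu$, and hence $\eta_\lambda\ll\eta^j_\mu\le\gamma_{t_j}$ for large $j$. Thus $\eta_\lambda\in I(\gamma)$, and
\[
\Bu^+(\eta_\lambda)\le\Bu^+_{t_j}(\eta^j_\mu)-\ell(\eta_\lambda,\eta^j_\mu).
\]
By \eqref{calib}, this gives $\Bu^+(\eta_\lambda)\le b_0+L_\lambda$. Steepness gives $\Bu^-(\eta_\lambda)\ge b_0+L_\lambda$. Since $\Bu^-\le\Bu^+$, the concatenation is adapted. Every subsequence has a further subsequence with these properties, which proves the last assertion.
\end{proof}

In \cite{BGMOS1,BGMOS2}, ellipticity is obtained by linearizing the $p$-d'Alembertian. Because all our gradients have unit length, we can express the same mechanism by an algebraic identity.

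\begin{proposition}[Equality and differentiability]\label{P:agree}
The set $U$ is open. On it, $\Bu:=\Bu^+=\Bu^-$ is $C^1$ and satisfies $\dv_V\nabla\Bu=0$ weakly. Every adapted curve is an integral curve of $\nabla\Bu$. In particular, $\nabla\Bu$ is a future timelike unit vector field on $U$.
\end{proposition}

\begin{proof}
Let $\sigma$ be adapted, let $x=\sigma_0$, and let $\mathcal V\subset TM$ be a small compact neighbourhood of $\sigma_0'$. By Proposition \ref{P:coray} and its time reverse, there are $T>0$ and a coordinate ball $B\subset I^+(\gamma_{-T})\cap I^-(\gamma_T)$ centred at $x$ with the following property. For $y\in B$ and $t\ge T$, every maximizer from $y$ to $\gamma_t$, or from $\gamma_{-t}$ to $y$, has its unit velocity at $y$ in $\mathcal V$. Proposition \ref{P:comparison} then gives
\begin{equation}\label{gradients}
\nabla\Bu_t^\pm\in\mathcal V\quad\text{and}\quad|\nabla\Bu_t^\pm|=1\qquad\text{a.e.\ on }B,\text{ for }t\ge T .
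\end{equation}
In particular, the $\Bu_t^\pm$ are equi-Lipschitz on $B$ and converge uniformly there. Both $\ell(\cdot,\gamma_t)$ and $\ell(\gamma_{-t},\cdot)$ exceed $t-T$ on $B$. So \eqref{comparison} gives, for $t>T$ and $0\le\phi\in C^1_c(B)$,
\begin{equation}\label{subsuper}
\pm\int d\phi(\nabla\Bu_t^\pm)\,d\mm\le\frac C{t-T}\int\phi\,d\mm .
\end{equation}

Set $u_t:=\Bu_t^+-\Bu_t^-\ge0$ and $W:=\nabla\Bu_t^++\nabla\Bu_t^-$. Then $du_t(W)=|\nabla\Bu_t^+|^2-|\nabla\Bu_t^-|^2=0$. Hence the matrix
\[
a^{ij}:=\frac{2W^iW^j}{g(W,W)}-g^{ij}
\]
satisfies $a^{ij}\p_ju_t=-g^{ij}\p_ju_t$. By \eqref{gradients}, it is bounded and uniformly positive definite, independently of $t$. Adding the two inequalities in \eqref{subsuper}, we get
\[
\int a^{ij}\,\p_ju_t\,\p_i\phi\,d\mm\ge-\frac{2C}{t-T}\int\phi\,d\mm .
\]
The weak Harnack inequality for nonnegative supersolutions \cite[Thm.~8.18]{GilT} now yields, on a smaller concentric ball $B'$,
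\[
\|u_t\|_{L^1(B')}\le C\Big(u_t(x)+\frac1{t-T}\Big)\longrightarrow0 .
\]
Thus $\Bu^+=\Bu^-=:\Bu$ on $B'$. Passing to the weak limit in \eqref{subsuper} shows that $\dv_V\nabla\Bu=0$ there.

Let $y\in B'$. Short initial arcs of maximizers from $y$ to $\gamma_t$ subconverge in $C^1$ to a maximizer whose initial velocity is timelike. By uniform convergence of $\Bu_t^+$, the function $\Bu$ increases at unit rate with respect to proper time along this limit. Using $\Bu_t^-$, we get such an arc ending at $y$ as well. By steepness, the concatenation of the two arcs is a maximizer. It is therefore $C^1$ and timelike, hence adapted. So $B'\subset U$, and $U$ is open.

Finally, let $\xi:=g(\sigma_0',\cdot)$, viewed as a linear function in the chart. Since $\mathcal V$ was arbitrary, \eqref{gradients} shows that for each $\eps>0$ the function $\Bu-\xi$ is $\eps$-Lipschitz on some neighbourhood of $x$. Hence $\Bu$ is strictly differentiable at $x$, with $\nabla\Bu(x)=\sigma_0'$. This holds at every point of $U$, so $\Bu\in C^1(U)$.
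\end{proof}

Conversely, every integral curve of $X:=\nabla\Bu$ in $U$ is adapted, since $|X|=1=d\Bu(X)$.

\section{The Busemann function has parallel gradient}

\begin{proposition}[Equality in the Bochner inequality]\label{P:parallel}
We have $X\in W^{1,q}_{loc}(U)$, with $\nabla X=0$ and $dV(X)=0$ a.e. If $g$ is locally Lipschitz or $C^1$, so is $X$.
\end{proposition}

\begin{proof}
We first show $\Bu\in W^{2,2}_{loc}$ by difference quotients, as is done for more regular metrics in \cite{BGMOS2,Braun}. In a chart, put
\[
F^i(x,\xi):=e^{-V}|\det g|^{1/2}\,(g^{kl}\xi_k\xi_l-2)\,g^{ij}\xi_j .
\]
This is a polynomial in $\xi$ with coefficients in $W^{1,q}$. Since $|d\Bu|=1$, Proposition \ref{P:agree} says that $\p_i[F^i(x,d\Bu)]=0$ weakly. At $\xi=d\Bu(x)$, the matrix
\[
\p_{\xi_j}F^i=e^{-V}|\det g|^{1/2}(2X^iX^j-g^{ij})
\]
is positive definite. Let $e$ be a coordinate vector. For small $\delta$, the difference quotient $w:=(\Bu(\cdot+\delta e)-\Bu)/\delta$ locally solves $\p_i(a^{ij}\p_jw+f^i)=0$, where
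\begin{align*}
a^{ij}(x)&:=\int_0^1\p_{\xi_j}F^i\big(x+\delta e,\,(1-s)d\Bu(x)+s\,d\Bu(x+\delta e)\big)\,ds,\\
f^i(x)&:=\big[F^i(x+\delta e,d\Bu(x))-F^i(x,d\Bu(x))\big]/\delta .
\end{align*}
By continuity of $d\Bu$, the $a^{ij}$ are bounded and uniformly elliptic. The $f^i$ are bounded in $L^2$, and $w$ is bounded, uniformly in $\delta$. Testing with $\chi^2w$ for a cutoff $\chi$ bounds $\int\chi^2\|dw\|^2$ uniformly. Hence $X\in C^0\cap W^{1,2}_{loc}$.

Since $X$ is a unit gradient, $\nabla X$ is self-adjoint, takes values in the spacelike hyperplane $X^\perp$, and annihilates $X$. Also $\dv X=dV(X)$. Therefore
\[
\tr(\nabla X\circ\nabla X)\ge\frac{dV(X)^2}{n-1},
\]
and the left side vanishes only where $\nabla X=0$. As $\nabla_XX=0$ and $\dv_VX=0$, Lemma \ref{L:bochner} gives
\[
\tr(\nabla X\circ\nabla X)+\kappa\,dV(X)^2\le0\quad\text{a.e.}
\]
By \eqref{kappa}, we conclude first that $dV(X)=0$, and then that $\nabla X=0$. In coordinates $\p_iX^k=-\Gamma^k_{ij}X^j$, which gives the stated regularity.
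\end{proof}

Thus $\Bu\in W^{2,q}_{loc}(U)$, and
\[
G:=2\,d\Bu\otimes d\Bu-g
\]
is a Riemannian metric of class $W^{1,q}_{loc}$ on $U$. It has the same Levi-Civita connection as $g$, and $X$ is also the $G$-gradient of $\Bu$. Since $X$ need not be Lipschitz, the usual theory of ordinary differential equations does not provide its flow. The following construction does.

\begin{proposition}[Local product structure]\label{P:box}
Each point of $U$ has a $C^1$ chart $(t,y)$, with $t=\Bu$ and with image the product of an interval and a ball, in which
\[
X=\p_t,\qquad g=dt^2-h_{ij}(y)\,dy^idy^j,\qquad V=V(y).
\]
\end{proposition}

\begin{proof}
Since $X$ is parallel, all $w,\phi\in W^{2,q}_{loc}$ satisfy
\begin{equation}\label{leibniz}
X\big(G(dw,d\phi)\big)=G\big(d(Xw),d\phi\big)+G\big(dw,d(X\phi)\big)\quad\text{a.e.}
\end{equation}
Let $w$ be $G$-harmonic, so that $w\in W^{2,q}_{loc}$ by Lemma \ref{L:harmonic}, and let $\phi\in C_c^\infty$. Integrate \eqref{leibniz} against $\vol_G$. The left side integrates to zero because $\dv X=0$. So does the last term, because $X\phi$ is an admissible test function. Hence $Xw$ is harmonic, and by induction so is every $X^kw$.

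Fix $x\in U$, and let $w$ be harmonic near the closure of a coordinate ball $B_{2R}$ centred at $x$. Apply the gradient estimate of Lemma \ref{L:harmonic} $k$ times, shrinking the radius by $R/k$ each time. This gives $\sup_{B_R}|X^kw|\le(Ck/R)^k\sup_{B_{2R}}|w|$. Since $k^k\le e^kk!$, the second estimate of that lemma yields
\[
\|X^kw\|_{W^{2,q}(B_{R/2})}\le C_1^{k+1}\,k!
\]
for some $C_1$ independent of $k$. Put $\tau:=\Bu-\Bu(x)$. On a small ball where $|\tau|\le1/(2C_1)$, we have $\|\tau^k\|_{W^{2,q}}\le C(1+k^2)(2C_1)^{-k}$. As $W^{2,q}$ is an algebra, the series
\[
\hat w:=\sum_{k=0}^\infty\frac{(-\tau)^k}{k!}\,X^kw
\]
converges there in $W^{2,q}$, and hence in $C^1$. Since $X\tau=1$, the series for $X\hat w$ telescopes to zero. At $x$ we have $d\hat w=dw-(Xw)\,d\Bu$, which is a projection of $dw$ onto the annihilator of $X$.

Apply this construction to the $n$ components of a harmonic chart at $x$. Among the resulting functions we can select $y^1,\dots,y^{n-1}$ with independent differentials at $x$. Then $(\Bu,y)$ is a $C^1$ chart near $x$ in which $X=\p_t$, and we restrict it to a product. We have $G(d\Bu,d\Bu)=1$ and $G(d\Bu,dy^i)=Xy^i=0$. The functions $G(dy^i,dy^j)$ and $V$ lie in $W^{1,q}$, a class preserved by $C^1$ changes of variables. By \eqref{leibniz} and Proposition \ref{P:parallel}, they are annihilated by $X$, so they do not depend on $t$. Thus $G=dt^2+h(y)$, and $g=2\,dt^2-G$ has the stated form.
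\end{proof}

We call such charts {\bf product boxes}. They show that integral curves of $X$ are unique, and that the maximal flow $\Fl$ of $X$ is a $C^1$ map with open domain. The flow preserves $g$, $X$ and $V$, and $\Bu\circ\Fl_s=\Bu+s$.

\section{The local product fills the spacetime}\label{S:global}

The use of causal diamonds to prevent flow lines from ending goes back to Galloway \cite{Gal}. Claims 1--3 below rework the version of this argument in \cite{BGMOS2}. Claim 4 is in the spirit of the inextendibility argument of Galloway, Ling and Sbierski \cite{GLS}.

\begin{theorem}[Global product structure]\label{T:product}
We have $U=M$, and the flow of $X$ is complete. The $C^1$ hypersurface $S_0:=\{\Bu=0\}$ is complete for the metric $h_0:=-g|_{TS_0}$. The map $\Fl:(\R\times S_0,dt^2-h_0)\to(M,g)$ is an isometric $C^1$ diffeomorphism.
\end{theorem}

\begin{proof}
Let $U_0$ be the component of $U$ containing $\gamma$.

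{\sc Claim 1: no forward or backward half of a maximal flow line lies in a compact subset of $M$.}
Apply Proposition \ref{P:coray} with $x_j=x\in U$. It gives an adapted curve through $x$ which is future inextendible in $M$. This curve is an integral curve of $X$ in $U$, and by global hyperbolicity its future half lies in no compact set. The past direction is symmetric.

{\sc Claim 2: the flow is complete on $U_0$.}
The flow line $\gamma$ is complete. By connectedness, it suffices to show that if one flow line through a product box is complete, then all of them are.

Let $\Sigma$ be a slice $\{t={\rm const}\}$ of the box. Let $\zeta:[0,L]\to\Sigma$ be a $C^1$ curve of unit $h$-speed, and suppose the flow line through $\zeta_0$ is complete. The forward existence time $c(u)\in(0,\infty]$ of the flow from $\zeta_u$ is lower semicontinuous in $u$. Suppose it is finite somewhere. Then $c(u)+u$ attains a finite minimum $T$ at some $u_*$. For $0\le s<c(u_*)$ and $0\le v\le u_*$, we have
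\[
s+v<T-u_*+v\le c(u_*-v).
\]
Hence the curve $v\mapsto\Fl_{s+v}(\zeta_{u_*-v})$ is defined on $[0,u_*]$. It is future null, because the flow is isometric. Therefore
\[
\zeta_{u_*}\le\Fl_s(\zeta_{u_*})\le\Fl_{s+u_*}(\zeta_0)\le\Fl_T(\zeta_0).
\]
So the forward flow line from $\zeta_{u_*}$ stays in a compact diamond, contradicting Claim 1. Backward completeness is symmetric.

For the moment, let $S_0$ denote $U_0\cap\{\Bu=0\}$. By Claim 2, $\Fl:\R\times S_0\to U_0$ is an isometric $C^1$ diffeomorphism. In particular, $S_0$ is connected. Let ${\sf d}$ be the distance induced by $h_0$. Lifting almost shortest curves of constant speed, we find
\begin{equation}\label{productbound}
\ell(\Fl_sz,\Fl_tz')\ge\sqrt{(t-s)^2-{\sf d}(z,z')^2}\qquad\text{if }t-s>{\sf d}(z,z').
\end{equation}

{\sc Claim 3: $S_0$ is complete.}
Let $z_k\in S_0$ satisfy ${\sf d}(z_k,\gamma_0)<R$. We show that a subsequence converges in $S_0$. By \eqref{productbound}, the maximizers $[-1,1]\ni s\mapsto\Fl_sz_k$ lie in the compact diamond $J^+(\gamma_{-R-1})\cap J^-(\gamma_{R+1})$. By Lemma \ref{L:stable}(i), a subsequence converges to a maximizer $\sigma$ of length $2$. This limit is timelike, so the proper time parametrizations converge as well. For large $t$, upper semicontinuity of $\ell$ and \eqref{productbound} give
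\[
\ell(\sigma_s,\gamma_t)\ge\sqrt{(t-s)^2-R^2},\qquad\ell(\gamma_{-t},\sigma_s)\ge\sqrt{(t+s)^2-R^2}.
\]
Hence $\sigma_s\in I(\gamma)$ and $\Bu^+(\sigma_s)\le s\le\Bu^-(\sigma_s)$. So $\sigma$ is adapted on $(-1,1)$, and $\sigma_0=\lim z_k$ lies in $U$. Since $U_0$ is relatively closed in $U$, we get $\sigma_0\in S_0$.

{\sc Claim 4: $U_0=M$.}
Otherwise there is a point $x\in\p U_0$. In a chart around $x$, choose $x'$ such that the straight segment from $x$ to $x'$ is timelike. If $x'\in U_0$, follow this segment from $x'$ towards $x$. If $x'\notin U_0$, follow the segment to $x'$ from a point of $U_0$ close to $x$. In either case, stopping at the first exit from $U_0$, we obtain a timelike curve $\xi:[0,1]\to M$ with $\xi([0,1))\subset U_0$ and $\xi_1\notin U_0$. By time symmetry, we may assume it is future-directed.

Write $\xi_s=\Fl_{t(s)}z(s)$ for $s<1$. Then ${\sf d}(z(s),z(s'))\le t(s')-t(s)$ for $s\le s'$. If $t$ were bounded, Claim 3 would give $\xi_1\in U_0$. Hence $\Delta(s):=t(s)-t(0)\to\infty$. But then \eqref{productbound} gives
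\[
\ell(\Fl_{-1}\xi_0,\xi_1)\ge\ell(\Fl_{-1}\xi_0,\xi_s)\ge\sqrt{(\Delta(s)+1)^2-\Delta(s)^2}\longrightarrow\infty,
\]
contradicting (G2).
\end{proof}

It remains to give the spatial factor a smooth structure and to compute its curvature.

\begin{proof}[Proof of Theorem \ref{T:main}]
By Whitney approximation, choose $f\in C^\infty(M)$ with $|f-\Bu|<1$ and $|df(X)-1|<\frac12$. Each level set of $f$ is a smooth hypersurface, and each flow line meets it exactly once, transversally. By Fubini's theorem, $V$ and the tensor $d\Bu\otimes d\Bu-g$ restrict to $W^{1,q}_{loc}$ fields on almost every level set. Fix such a level set $S$, and call the restrictions $V_S$ and $h$. Define
\[
\Phi(t,z):=\Fl_{t-\Bu(z)}(z).
\]
The tensor $d\Bu\otimes d\Bu-g$ is invariant under the flow, has kernel spanned by $X$, and restricts to $h_0$ on $S_0$. So $\Phi(0,\cdot)$ is a $C^1$ isometry from $(S,h)$ onto $(S_0,h_0)$. By Theorem \ref{T:product}, $h$ is complete and $\Phi$ is a $C^1$ diffeomorphism with $\Phi^*g=dt^2-h$. The statements about $\gamma$ and $V$ hold because $\gamma$ is a flow line and $V$ is invariant under the flow.

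If $g$ is locally Lipschitz or $C^1$, then by Proposition \ref{P:parallel} so are $d\Bu$, $G$ and $h$. Since $\Phi^*G=dt^2+h$, all the regularity assertions about $\Phi$ follow from Lemma \ref{L:isometry}.

In particular, $\Phi$ transfers the inequality $\BB\ge0$ of Lemma \ref{L:bochner} to $\R\times S$. Let $Y$ be a vector field on $S$ and let $\psi\ge0$ be compactly supported, both in $C^0\cap W^{1,2}_{loc}$. Choose $0\le\chi\in C_c^\infty(\R)$ with $\int\chi=1$. For large $\lambda$, the field $\lambda\p_t+Y$ is timelike near $\R\times\spt\psi$. In $\BB(\lambda\p_t+Y,\chi\psi)$, the only term involving $\lambda$ is $\lambda\chi'\psi\dv_VY$, which integrates to zero. What remains is $\BB(Y,\psi)$ computed on $(S,h,V_S)$, with the same $\kappa$. Since $(N-1)-(n-1)=N-n$, Lemma \ref{L:bochner} gives $\Rc^{(h,N-1,V_S)}\ge0$.
\end{proof}

\section{Outlook}

Theorem \ref{T:main} does not reach the full class $C^0\cap W^{1,2}_{loc}$ of continuous Geroch--Traschen metrics, for which the question is also raised in \cite{BGMOS2}. Two obstacles remain. First, Lemma \ref{L:riccati} needs the curvature error to be small in $L^p$ for some $p>n/2$, whereas in that class mollification gives smallness only in $L^1$. Second, we do not know whether the energy condition by itself forces a $W^{1,q}_{loc}$ metric to be timelike regular. If it does, that hypothesis can be removed from Theorem \ref{T:main}. We have also not addressed Newman's version of the theorem \cite{New}, in which timelike geodesic completeness replaces global hyperbolicity.

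\appendix
\section{Harmonic functions and isometries of Sobolev metrics}

The results of this appendix are standard. Let $G$ be a Riemannian metric of class $W^{1,q}_{loc}$ on an $n$-manifold, where $q>n$. A function $w\in W^{1,2}_{loc}$ is {\bf harmonic} if $\int G(dw,d\phi)\,d\vol_G=0$ for all $\phi\in C_c^1$.

\begin{lemma}[Interior estimates and harmonic charts]\label{L:harmonic}
Harmonic functions lie in $W^{2,q}_{loc}$. Given a relatively compact coordinate ball $B_{2R}$, there is $C$ such that every harmonic function $w$ on it satisfies
\[
\sup_{B_\rho}\|dw\|\le\frac C\delta\sup_{B_{\rho+\delta}}|w|\quad(\rho+\delta\le2R),\qquad
\|w\|_{W^{2,q}(B_{R/2})}\le C\sup_{B_R}|w| .
\]
Every point lies in a $C^1$ chart whose components are harmonic.
\end{lemma}

\begin{proof}
The coefficients of the equation are H\"older continuous. So weak solutions are $C^{1,\alpha}$, with interior estimates \cite[\S8.11]{GilT}. Rescaling these estimates to balls of radius $\delta$ gives the first inequality. As $dw$ is locally bounded and $\p G\in L^2_{loc}$, difference quotients give $w\in W^{2,2}_{loc}$. The equation then shows $|G^{ij}\p_i\p_jw|\le C\|\p G\|\,\|dw\|\in L^q_{loc}$. The interior $L^q$ theory \cite[Thm.~9.11, Lem.~9.16]{GilT} gives $w\in W^{2,q}_{loc}$ and the second inequality. Harmonic charts exist for every H\"older continuous metric \cite[\S2]{Tay}.
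\end{proof}

The next argument is Taylor's \cite{Tay}, and its last step appears in Calabi--Hartman \cite{CH}. Braun \cite{Braun} treats general isometries of H\"older and Lipschitz Lorentzian metrics.

\begin{lemma}[Regularity of isometries]\label{L:isometry}
Let $\Phi$ be a $C^1$ diffeomorphism with $\Phi^*G=\bar G$, where $G$ and $\bar G$ are Riemannian metrics of class $W^{1,q}_{loc}$. Then $\Phi\in W^{2,q}_{loc}$. If both metrics are locally Lipschitz, then $\Phi\in C^{1,1}_{loc}$. If both are $C^1$, then $\Phi\in C^2$.
\end{lemma}

\begin{proof}
Let $w$ be a $G$-harmonic chart. The components of $w\circ\Phi$ are $\bar G$-harmonic, so both $w$ and $w\circ\Phi$ lie in $W^{2,q}_{loc}$. The $C^1$ diffeomorphisms of this class are closed under inversion and composition. Hence $\Phi=w^{-1}\circ(w\circ\Phi)\in W^{2,q}_{loc}$. Differentiating $\Phi^*G=\bar G$ now gives
\[
\p_i\p_j\Phi^k=\bar\Gamma^l_{ij}\,\p_l\Phi^k-(\Gamma^k_{lm}\circ\Phi)\,\p_i\Phi^l\,\p_j\Phi^m\quad\text{a.e.}
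\]
The right side is locally bounded for Lipschitz metrics, and continuous for $C^1$ metrics.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEE} J.~K. Beem, P.~E. Ehrlich, K.~L. Easley, \emph{Global Lorentzian geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem{Octet} T.~Beran, M.~Braun, M.~Calisti, N.~Gigli, R.~J. McCann, A.~Ohanyan, F.~Rott, C.~S\"amann, \emph{A nonlinear d'Alembert comparison theorem and causal differential calculus on metric measure spacetimes}, arXiv:2408.15968.

\bibitem{Braun} M.~Braun, \emph{$p$-Harmonic gauge and the regularity of spacetime isometries}, arXiv:2611.29643.

\bibitem{BGMOS1} M.~Braun, N.~Gigli, R.~J. McCann, A.~Ohanyan, C.~S\"amann, \emph{An elliptic proof of the splitting theorems from Lorentzian geometry}, arXiv:2410.12632.

\bibitem{BGMOS2} M.~Braun, N.~Gigli, R.~J. McCann, A.~Ohanyan, C.~S\"amann, \emph{A Lorentzian splitting theorem for continuously differentiable metrics and weights}, arXiv:2507.06836.

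\bibitem{BS} M.~Braun, M.~S\'alamo Candal, \emph{Comparison theory for Lipschitz spacetimes}, arXiv:2603.24195.

\bibitem{CH} E.~Calabi, P.~Hartman, \emph{On the smoothness of isometries}, Duke Math. J. 37 (1970).

\bibitem{CGHKS} M.~Calisti, M.~Graf, E.~Hafemann, M.~Kunzinger, R.~Steinbauer, \emph{Hawking's singularity theorem for Lipschitz Lorentzian metrics}, arXiv:2501.18450.

\bibitem{Case} J.~S. Case, \emph{Singularity theorems and the Lorentzian splitting theorem for the Bakry--Emery--Ricci tensor}, J. Geom. Phys. 60 (2010).

\bibitem{CG} P.~T. Chru\'sciel, J.~D.~E. Grant, \emph{On Lorentzian causality with continuous metrics}, Classical Quantum Gravity 29 (2012).

\bibitem{DL} R.~J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).

\bibitem{Esch} J.-H. Eschenburg, \emph{The splitting theorem for space-times with strong energy condition}, J. Differential Geom. 27 (1988).

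\bibitem{Gal} G.~J. Galloway, \emph{The Lorentzian splitting theorem without the completeness assumption}, J. Differential Geom. 29 (1989).

\bibitem{GLS} G.~J. Galloway, E.~Ling, J.~Sbierski, \emph{Timelike completeness as an obstruction to $C^0$-extensions}, Comm. Math. Phys. 359 (2018).

\bibitem{GT87} R.~Geroch, J.~Traschen, \emph{Strings and other distributional sources in general relativity}, Phys. Rev. D 36 (1987).

\bibitem{GilT} D.~Gilbarg, N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Graf} M.~Graf, \emph{Singularity theorems for $C^1$-Lorentzian metrics}, Comm. Math. Phys. 378 (2020).

\bibitem{GL} M.~Graf, E.~Ling, \emph{Maximizers in Lipschitz spacetimes are either timelike or null}, Classical Quantum Gravity 35 (2018).

\bibitem{KRSV} M.~Kunzinger, M.~Reintjes, R.~Steinbauer, I.~Vega-Gonz\'alez, \emph{The Hawking singularity theorem for H\"older continuous metrics with $L^p$-bounded curvature}, arXiv:2604.27023.

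\bibitem{KS} M.~Kunzinger, C.~S\"amann, \emph{Lorentzian length spaces}, Ann. Global Anal. Geom. 54 (2018).

\bibitem{LLS} C.~Lange, A.~Lytchak, C.~S\"amann, \emph{Lorentz meets Lipschitz}, Adv. Theor. Math. Phys. 25 (2021).

\bibitem{McC} R.~J. McCann, \emph{Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity}, Camb. J. Math. 8 (2020).

\bibitem{New} R.~P.~A.~C. Newman, \emph{A proof of the splitting conjecture of S.-T. Yau}, J. Differential Geom. 31 (1990).

\bibitem{PW} P.~Petersen, G.~Wei, \emph{Relative volume comparison with integral curvature bounds}, Geom. Funct. Anal. 7 (1997).

\bibitem{Sae} C.~S\"amann, \emph{Global hyperbolicity for spacetimes with continuous metrics}, Ann. Henri Poincar\'e 17 (2016).

\bibitem{Tay} M.~Taylor, \emph{Existence and regularity of isometries}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{TG} J.-H. Treude, J.~D.~E. Grant, \emph{Volume comparison for hypersurfaces in Lorentzian manifolds and singularity theorems}, Ann. Global Anal. Geom. 43 (2013).

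\bibitem{WW} E.~Woolgar, W.~Wylie, \emph{Curvature-dimension bounds for Lorentzian splitting theorems}, J. Geom. Phys. 132 (2018).

\bibitem{WY} W.~Wylie, D.~Yeroshkin, \emph{On the geometry of Riemannian manifolds with density}, arXiv:1602.08000.

\end{thebibliography}

\end{document}
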